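\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\hu}{\widehat{u}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Branching Brownian motion in inhomogeneous environments]{The extremal process of branching Brownian motion in inhomogeneous and random environments on $\R$}
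\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a branching Brownian motion on $\R$ whose branching rate $\xi(x)$ lies between two positive constants, together with the associated equation
\[
u_t=\tfrac12u_{xx}+\xi(x)F(u),\qquad x\in\R,\ t>0.
\]
For mixing random rates the maximal position is known to be tight around its median. Our aim is to describe the whole configuration of particles near the maximum. We first show that the steepest entire solution of the equation is rigid: its time translates and zero are the only entire solutions below it. From this and a weighted comparison lemma we deduce, for every rate $\xi$, that the maximum and the extremal process are tight, and that the extremal process is asymptotically a Poisson cluster process whose intensity is a deterministic measure multiplied by one random variable. No stationarity or mixing is needed. Finally, for stationary ergodic rates, we identify the cluster measure as a function of the environment seen from the front, and we prove that the time average of the quenched law of the extremal process converges almost surely.
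\end{abstract}

\maketitle

\section{Introduction and main results}

The object of this paper is the following particle system on $\R$. It starts from a single particle. Particles move as independent standard Brownian motions, and a particle at $x$ splits at rate $\xi(x)$, leaving $k$ particles with probability $p_k$. We assume that
\begin{equation}\label{hyp-p}
\sum_{k\ge2}p_k=1,\qquad \sum_{k\ge2}k^2p_k<\infty,
\end{equation}
and that, for two fixed constants $\xi_\pm$,
\begin{equation}\label{hyp-xi}
\xi \text{ is locally H\"older continuous and } 0<\xi_-\le\xi(x)\le\xi_+\text{ for }x\in\R .
\end{equation}
A function satisfying \eqref{hyp-xi} is called an {\bf environment}. Let $X_\nu(t)$, $\nu\in N_t$, be the positions at time $t$, let $(\cF_t)$ be the natural filtration, and let $\Pb_x$ be the law of the system started at $x$. We write $\Pb=\Pb_0$. The maximum $M_t=\max_\nu X_\nu(t)$ has a unique median $m_t$ under $\Pb$. The {\bf extremal process} is
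\[
\cE_t=\cE_{t,m_t},\qquad\text{where}\quad \cE_{t,y}=\sum_{\nu\in N_t}\delta_{X_\nu(t)-y}.
\]

The system is dual to the Fisher--KPP equation
\begin{equation}\label{E}
u_t=\tfrac12u_{xx}+\xi(x)F(u),\qquad F(u)=1-u-\sum_kp_k(1-u)^k .
\end{equation}
All solutions in this paper take values in $[0,1]$. If $u(t,x;\vp)$ denotes the solution with Borel initial function $\vp$, then McKean's formula \cite{Mc} reads
\begin{equation}\label{McKean}
1-u(t,x;\vp)=\Eb_x\prod_{\nu\in N_t}\big(1-\vp(X_\nu(t))\big).
\end{equation}

When $\xi$ is constant, the front is well understood. Bramson \cite{Br} found the asymptotics of $m_t$, and Lalley and Sellke \cite{LS87} showed that $M_t-m_t$ converges to a randomly shifted Gumbel variable. A\"id\'ekon, Berestycki, Brunet and Shi \cite{ABBS} and Arguin, Bovier and Kistler \cite{ABK} proved that $\cE_t$ converges to a randomly shifted, decorated Poisson process. Localized inhomogeneities were treated in \cite{LS88,LS89}. For periodic $\xi$, the law of the maximum was described by Lubetzky, Thornett and Zeitouni \cite{LTZ}. For general recurrent branching diffusions on the line, Lalley and Sellke \cite{LS92} used sign changes to show that the law of the maximum converges after a deterministic change of the space scale.

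Less is known when $\xi$ is random. The speed of the front was found by G\"artner and Freidlin \cite{GF}. Its fluctuations are Gaussian under additional hypotheses \cite{No,DS}; see \cite{CD} for the lattice. The transition zone of \eqref{E} may be unbounded \cite{CDS}, so tightness of $M_t-m_t$ is already delicate. After a subsequential result of Kriechbaum \cite{Kr} on the lattice, it was proved by \v{C}ern\'y, Drewitz and Oswald \cite{CDO} for almost every realization of a stationary $\psi$-mixing environment. To our knowledge, neither the limit law of $M_t-m_t$ nor the structure of $\cE_t$ has been determined in a random environment. One obstacle is that the proofs for constant rates use the position of the front up to $O(1)$, whereas in a random environment this position is a complicated functional of $\xi$.

We address these two questions without locating the front. The method is the steepness argument, which goes back to \cite{KPP}. We use it in the form developed by Ducrot, Giletti and Matano \cite{DGM} and by Ding and Matano \cite{DM} for propagating terraces. A limit of solutions with Heaviside data is steeper than every entire solution, and only one entire solution through a given point has this property. Hence the limit inherits every symmetry that preserves steepness. In \cite{DM} the symmetry is the period map, and the limit turns out to be a periodic traveling wave. Our medium has no spatial symmetry. We use instead the operations that the branching structure induces on entire solutions.

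\subsection{Steepness and cluster measures: some definitions}

Since $\xi$ depends on $x$, we compare functions without translating them in space, as in \cite{DGM,Na}. Our fronts increase from left to right.

\begin{definition}\label{def-steep}
A function $v_1$ on $\R$ is {\bf steeper than} $v_2$ if there are no points $x_1<x_2$ with $v_1(x_1)>v_2(x_1)$ and $v_1(x_2)<v_2(x_2)$. An entire solution $W_1$ of \eqref{E} is steeper than $W_2$ if $W_1(t,\cdot)$ is steeper than $W_2(t,\cdot)$ for all $t\in\R$. It is {\bf steepest} if it is steeper than every entire solution.
\end{definition}

The Heaviside function $H_y=\mathbf 1_{[y,\infty)}$ is steeper than every function with values in $[0,1]$. We put
\[
\hu_y(t,x)=u(t,x;H_y)=\Pb_x(M_t\ge y).
\]
Let $\cD_K$ be the set of Borel functions $\vp:\R\to[0,1]$ vanishing on $(-\infty,-K)$, and let $\cD=\bigcup_{K\ge0}\cD_K$. Let $\cD^*$ consist of the elements of $\cD$ that are not almost everywhere zero. We write $\vp_y=\vp(\cdot-y)$. For $\vp\in\cD^*\cap\cD_K$ and $y\ge K+1$, the {\bf arrival time} at the origin is
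\[
\tau_y(\vp)=\inf\{t>0:\ u(t,0;\vp_y)=1/2\},\qquad\text{and we set}\quad\sigma_y=\tau_y(H_0).
\]
Thus $\sigma_y$ is the first time at which $m_t=y$. It is nondecreasing in $y$.

Let $\cN$ be the space of locally finite point measures on $(-\infty,\infty]$, with the vague topology. For $\zeta\in\cN$ without a point at $+\infty$ and $\vp\in\cD$, put $G(\vp,\zeta)=\prod_{x\in\zeta}(1-\vp(x))$.

\begin{definition}\label{def-cluster}
A {\bf cluster measure} is a measure $Q$ on $\cN\setminus\{0\}$ such that $Q(\max\zeta\ge h)<\infty$ for all $h\in\R$ and $Q(\max\zeta=\infty)=0$. We write
\[
Q[\vp]=\int\big(1-G(\vp,\zeta)\big)\,Q(d\zeta),\qquad\vp\in\cD,
\]
and $Q_n\to Q$ means that $Q_n[\vp]\to Q[\vp]$ for all $\vp\in\cD$. The {\bf Poisson cluster process} $\Gamma(Q)$ is the sum of the atoms of a Poisson process on $\cN$ with intensity $Q$.
\end{definition}

The expectation of $G(\vp,\Gamma(Q))$ is $\me^{-Q[\vp]}$, and $Q[H_h]=Q(\max\zeta\ge h)$. For a positive random variable $Z$, the process $\Gamma(ZQ)$ is defined conditionally on $Z$.

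\subsection{The steepest entire solution}

Our first theorem concerns equation \eqref{E} and is the tool for the other two.

\begin{theorem}\label{thm-U}
In every environment there is a unique steepest entire solution $U$ with $U(0,0)=1/2$. It has the following properties.
\begin{itemize}
\item[(i)] There are $\lambda\in(0,\infty)$ and an $\cF_\infty$-measurable variable $Z$, with $0<Z<\infty$ almost surely under every $\Pb_x$, such that
\begin{equation}\label{LS}
U(t,x)=1-\Eb_x\exp(-\me^{\lambda t}Z)\quad\text{for }(t,x)\in\R^2 .
\end{equation}
\item[(ii)] An entire solution that lies below some time translate of $U$ is either $0$ or a time translate of $U$.
\item[(iii)] For every $\vp\in\cD^*$, as $y\to\infty$ we have $u(\tau_y(\vp)+t,x;\vp_y)\to U(t,x)$ locally uniformly in $\R^2$, and
\begin{equation}\label{unif}
\sup_{t>0}\big|u(t,0;\vp_y)-U(t-\tau_y(\vp),0)\big|\to0 .
\end{equation}
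\end{itemize}
\end{theorem}

The solution $U$ is the critical traveling wave of Nadin \cite{Na}. For $\vp=H_0$, statement (iii) is in substance the theorem of \cite{LS92}, and formulas of type \eqref{LS} go back to the series \cite{LS87,LS88,LS89,LS92}. We claim no priority for these one-point statements, and we prove them because the rest depends on their proofs. The additional ingredient is the Liouville property (ii), which carries the convergence from Heaviside data to all of $\cD^*$. For constant $\xi$, the set of all entire solutions has recently been described by Guo, Wang and Zhou \cite{GWZ}.

\subsection{The extremal process in an arbitrary environment}

\begin{theorem}\label{thm-ext}
Let $\xi$ be any environment, and let $\lambda$ and $Z$ be as in Theorem \ref{thm-U}.
\begin{itemize}
\item[(i)] The families $(M_t-m_t)_{t\ge1}$ and $(\cE_t)_{t\ge1}$ are tight, in $\R$ and in $\cN$ respectively.
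\item[(ii)] There are a compact set $\cK$ of cluster measures and deterministic elements $Q_t\in\cK$ such that, for every $\vp\in\cD$ and every bounded $\cF_\infty$-measurable $Y$,
\[
\Eb\big[Y\,G(\vp,\cE_t)\big]-\Eb\big[Y\exp(-ZQ_t[\vp])\big]\to0\quad\text{as }t\to\infty .
\]
In particular, if $t_n\to\infty$ and $Q_{t_n}\to Q$, then $(Z,\cE_{t_n})$ converges in law to $(Z,\Gamma(ZQ))$.
\item[(iii)] For every $h\in\R$, $\ Q_t(\max\zeta\ge h)-\exp\big(-\lambda(\sigma_{m_t+h}-t)\big)\to0$ as $t\to\infty$.
\end{itemize}
\end{theorem}

The first half of (i) extends the theorem of \cite{CDO} from almost every realization of a mixing field to every function satisfying \eqref{hyp-xi}. Statement (ii) is the counterpart of the theorems of \cite{ABBS,ABK}: the early history of the system affects the front only through the single factor $Z$. By (iii), the leaders of the clusters form asymptotically a Poisson process with exponential intensity, provided that space is measured by the clock $\sigma$.

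\subsection{The limit law in a stationary ergodic environment}

Now let $\xi$ be random, with a law $\PP$ that is concentrated on \eqref{hyp-xi} and is stationary and ergodic under the shifts $\theta_y\xi=\xi(\cdot+y)$. We write $\Pb^\xi$, $\Eb^\xi$ to show the dependence on the environment.

\begin{theorem}\label{thm-erg}
The number $\lambda$ is almost surely constant. There is a measurable map $\xi\mapsto Q_\xi$ into the cluster measures for which the following statements hold.
\begin{itemize}
\item[(i)] For $\vp\in\cD$, the error
\[
\Delta_y=\big|\Eb^\xi G(\vp,\cE_{\sigma_y,y})-\Eb^\xi\exp(-ZQ_{\theta_y\xi}[\vp])\big|
\]
tends to $0$ in $\PP$-probability as $y\to\infty$, and $R^{-1}\int_1^R\Delta_y\,dy\to0$ almost surely as $R\to\infty$.
\item[(ii)] There is a deterministic probability measure $\Pi$ on the cluster measures, given by \eqref{Pi} below, such that for $\PP$-almost every $\xi$ and every bounded continuous $f$ on $(0,\infty)\times\cN$,
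\[
\lim_{T\to\infty}\frac1T\int_1^T\Eb^\xi f(Z,\cE_t)\,dt=\int\Eb^\xi f\big(Z,\Gamma(ZQ)\big)\,\Pi(dQ).
\]
In particular, for every $h\in\R$,
\[
\lim_{T\to\infty}\frac1T\int_1^T\Pb^\xi(M_t-m_t<h)\,dt=\int\Eb^\xi\exp\big(-ZQ[H_h]\big)\,\Pi(dQ).
\]
\item[(iii)] If $\PP$ is mixing, then under the annealed law $(Z,\cE_{\sigma_y,y})$ converges in distribution to $(Z,\Gamma(ZQ'))$ as $y\to\infty$. Here $Q'$ has the law of $Q_\xi$ and is independent of $Z$.
\end{itemize}
\end{theorem}

For constant $\xi$, statement (i) gives the convergence of $\cE_t$ proved in \cite{ABBS,ABK}, without using the asymptotics of $m_t$.

\begin{remark}
By (i), the quenched law at the front follows the environment that the front meets. One therefore cannot expect the time average in (ii) to be removable; for periodic rates, too, the limit in \cite{LTZ} is taken along subsequences. Statement (iii) needs no averaging, but it is indexed by the level $y$. We do not decide whether, for strongly mixing $\PP$, the annealed law of $\cE_t$ also converges along deterministic times. We do not give asymptotics for $m_t$ or a formula for $\lambda$.
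\end{remark}

\noindent{\bf Outline of the paper.} Section 2 collects facts on steepness, spreading and martingales. In Section 3 we construct $U$ and prove Theorem \ref{thm-U}. Section 4 treats the extremal process and contains the proof of Theorem \ref{thm-ext}. In Section 5 we show that the delay between two solutions has a limit in an ergodic medium, and we deduce Theorem \ref{thm-erg}.

\section{Preliminaries}

A constant is called {\bf universal} if it depends only on $\xi_\pm$ and $(p_k)$. By \eqref{hyp-p}, $F$ is concave and $C^2$ on $[0,1]$, positive on $(0,1)$, and zero at $0$ and $1$. With $r(x)=F'(0)\xi(x)$ we have
\begin{equation}\label{quad}
0\le r(x)u-\xi(x)F(u)\le Cu^2\quad\text{for }u\in[0,1],
\end{equation}
where $C$ is universal. We put $r_+=F'(0)\xi_+$ and $v=\sqrt{2r_+}$. By the strong maximum principle, an entire solution other than $0$ and $1$ takes values in $(0,1)$.

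\subsection{Preservation of steepness}

Steepness is clearly preserved under pointwise limits. We also need the following case of the zero-number principle.

\begin{lemma}\label{sturm}
{\rm(i)} If $\vp^1$ is steeper than $\vp^2$, then $u(t,\cdot;\vp^1)$ is steeper than $u(t,\cdot;\vp^2)$ for every $t>0$.

{\rm(ii)} If two entire solutions are steeper than each other, then they are ordered on $\R^2$. If in addition they agree at one point, they coincide.
\end{lemma}

\begin{proof}
(i) Let $\mathcal P$ be the class of bounded Borel functions that are steeper than $0$. It is stable under multiplication by bounded positive functions and under bounded pointwise limits. It is also stable under convolution with the heat kernel $q_s$. Indeed, if $z\in\mathcal P$ takes both signs, there is $y_0$ with $(y-y_0)z(y)\ge0$ for all $y$, and then
\[
\frac{(q_s*z)(x)}{q_s(x-y_0)}=\int z(y)\exp\Big(\frac{(y-y_0)(2x-y-y_0)}{2s}\Big)dy
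\]
is nondecreasing in $x$.

The difference $z$ of the two solutions satisfies $z_t=\frac12z_{xx}+cz$, where $c$ is bounded and is continuous for $t>0$. In the Feynman--Kac formula for $z$, replace the time integral of $c$ by Riemann sums. This writes $z(t,\cdot)$ as a bounded pointwise limit of functions obtained from $z(0,\cdot)$ by convolutions and positive multiplications. Hence $z(t,\cdot)\in\mathcal P$.

(ii) At each time the difference has a constant weak sign. One sign occurs along a sequence of times tending to $-\infty$, so the comparison principle orders the solutions. The last assertion follows from the strong maximum principle and forward uniqueness.
\end{proof}

\subsection{Spreading and arrival times}

Attach independent uniform variables in $[0,1]$ to the points of $\zeta$. Then $G(\vp,\zeta)$ is the probability that each variable exceeds the value of $\vp$ at its point. This shows that $|G(\vp,\zeta)-G(\vp',\zeta)|\le1-G(|\vp-\vp'|,\zeta)$. Consequently
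\begin{equation}\label{subadd}
|u(t,x;\vp)-u(t,x;\vp')|\le u(t,x;|\vp-\vp'|),\qquad|Q[\vp]-Q[\vp']|\le Q[\,|\vp-\vp'|\,].
\end{equation}
By concavity of $F$, if $u$ is a solution and $c\in[0,1]$, then $cu$ is a subsolution.

Let $B$ be a standard Brownian motion started at $0$. By \eqref{quad},
\begin{equation}\label{lin}
u(t,x;cH_y)\le c\,\me^{r_+t}\,\mathrm{Prob}(x+B_t\ge y).
\end{equation}
In particular $\hu_y(t,0)\le\exp(r_+t-y^2/2t)\le\me^{-v^2L}$ for $0<t\le y/v-L$ and $L>0$. So, with a universal $L$,
\begin{equation}\label{speed}
\sigma_y\ge y/v-L .
\end{equation}

\begin{lemma}\label{hair}
{\rm(i)} For each $\delta\in(0,1/2)$ there is $T_\delta$, independent of the environment, with the following property. If $u$ solves \eqref{E} for $t>t_1-1$ and $u(t_1,x_1)\ge\delta$, then $u(t,x_1)\ge1-\delta$ for all $t\ge t_1+T_\delta$.

{\rm(ii)} For each $\vp\in\cD^*\cap\cD_0$ there is $C(\vp)$, independent of the environment, such that
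\[
0\le\tau_y(\vp)-\sigma_y\le C(\vp)\quad\text{for }y\ge1 .
\]
\end{lemma}

\begin{proof}
Every solution of \eqref{E} is a supersolution of the equation with constant rate $\xi_-$. Every nonzero solution of that equation tends to $1$ locally uniformly \cite{AW}. In particular, arrival times are finite.

(i) Parabolic estimates give a universal bound on $u_x(t_1,\cdot)$. Hence $u(t_1,\cdot)\ge\delta/2$ on an interval around $x_1$ whose length depends only on $\delta$, and the comparison just described applies.

(ii) The lower bound follows from $\vp\le H_0$. Choose $T\ge1$, depending only on $\vp$, such that $u(t,y-1;\vp_y)\ge1/2$ for $t\ge T$. Comparison on the half-line $x\le y-1$, where $H_y$ vanishes, gives $u(t+T,x;\vp_y)\ge\frac12\hu_y(t,x)$. Thus $u(\sigma_y+T,0;\vp_y)\ge1/4$, and (i) yields $\tau_y(\vp)\le\sigma_y+T+T_{1/4}$.
\end{proof}

For $\vp\in\cD^*\cap\cD_K$ we have
\begin{equation}\label{recenter}
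\tau_y(\vp)=\tau_{y-K}(\vp_K),\qquad\sigma_y=\tau_{y-K}(H_K),\qquad\vp_K\in\cD_0 .
\end{equation}
Therefore $\tau_y(\vp)-\sigma_y$ is bounded as $y\to\infty$ for every $\vp\in\cD^*$.

\subsection{Entire solutions and martingales}

For a Borel function $g:\R^2\to[0,\infty)$, put
\[
S^g_s(t)=\sum_{\nu\in N_s}g\big(t-s,X_\nu(s)\big),\qquad s\ge0 .
\]
Let $W\not\equiv1$ be an entire solution and let $g_W=-\log(1-W)$. By \eqref{McKean} and the branching property, $\exp(-S^{g_W}_s(t))$ is a bounded martingale in $s$. It is the multiplicative martingale of \cite{LS87,Ne}. Hence $S_s^{g_W}(t)$ converges almost surely to some $Z_W(t)\in[0,\infty]$, and
\begin{equation}\label{mart}
1-W(t,x)=\Eb_x\me^{-Z_W(t)},\qquad\Eb_x\big[\me^{-Z_W(t)}\,\big|\,\cF_s\big]=\exp\big(-S_s^{g_W}(t)\big).
\end{equation}

We call $g$ {\bf admissible} if, for all $(t,x)$, the sum $S^g_s(t)$ converges $\Pb_x$-almost surely as $s\to\infty$ to a limit $S^g(t)\in[0,\infty]$ with $\Pb_x(S^g(t)<\infty)>0$. For example, $cg_W$ is admissible for every $c>0$.

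\begin{lemma}\label{super}
If $g$ is admissible, then $W^g(t,x)=1-\Eb_x\me^{-S^g(t)}$ is an entire solution, and $Z_{W^g}(t)=S^g(t)$ almost surely. If $g$ and $g'$ are admissible and $g(t,\cdot)$ is steeper than $g'(t,\cdot)$ for all $t$, then $W^g$ is steeper than $W^{g'}$.
\end{lemma}

\begin{proof}
Let $u_n$ be the solution that equals $1-\me^{-g(-n,\cdot)}$ at time $-n$. By \eqref{McKean},
\[
1-u_n(t,x)=\Eb_x\exp\big(-S^g_{t+n}(t)\big).
\]
So $u_n\to W^g$ pointwise, and $W^g$ is an entire solution by parabolic estimates. The assertion on steepness follows from Lemma \ref{sturm}(i). Next,
\[
\Eb_x\big[\exp(-S^g_{t+n}(t))\,\big|\,\cF_s\big]=\prod_{\nu\in N_s}\big(1-u_n(t-s,X_\nu(s))\big)\quad\text{for }t+n>s .
\]
Letting $n\to\infty$ and then $s\to\infty$, we obtain $\me^{-S^g(t)}=\me^{-Z_{W^g}(t)}$.
\end{proof}

\section{The steepest entire solution: proof of Theorem \ref{thm-U}}

We first construct $U$ from Heaviside data. Subsection 3.2 contains the one weighted estimate that the paper needs. With it we prove (i) and (ii) in Subsection 3.3, and we pass to general data in Subsection 3.4.

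\subsection{Convergence with Heaviside initial data}

The next lemma and its proof follow \cite[Lemmas 3.1 and 3.2]{DM}; see also \cite{DGM,Na}.

\begin{lemma}\label{heav}
There is a unique steepest entire solution $U$ with $U(0,0)=1/2$. It is strictly increasing in $t$, with $U(-\infty,x)=0$ and $U(\infty,x)=1$. Every steepest entire solution other than $0$ and $1$ is a time translate of $U$. Moreover, $\hu_y(\sigma_y+t,x)\to U(t,x)$ locally uniformly as $y\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{speed} and parabolic estimates, every sequence $y_n\to\infty$ has a subsequence along which $\hu_y(\sigma_y+t,x)$ converges to an entire solution $U$ with $U(0,0)=1/2$. Let $W$ be any entire solution. Since $H_y$ is steeper than $W(-\sigma_y,\cdot)$, Lemma \ref{sturm}(i) shows that $U$ is steeper than $W$. By Lemma \ref{sturm}(ii), $U$ is unique, and so the whole family converges.

Lemma \ref{hair}(i) gives $U(\infty,x)=1$. It also gives $U(-\infty,x)=0$, because otherwise $U(0,x)=1$. For $s>0$, the translate $U(\cdot+s,\cdot)$ is again steepest, so it is ordered with $U$. It cannot lie below $U$ or touch it, since $U(ns,0)\to1$. Thus $U$ is strictly increasing in $t$. Finally, a nonconstant steepest solution agrees at $(0,0)$ with some translate of $U$, and Lemma \ref{sturm}(ii) applies.
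\end{proof}

\subsection{A weighted comparison lemma}

Put $\gamma=64r_+$ and $\mu=\sqrt{2\gamma}=8v$, and define
\[
\|\vp\|=\int_\R|\vp(x)|\,\rho(x)\,dx,\qquad\rho(x)=\max\{\me^{-\mu x},\me^{-\mu x/2}\}.
\]
This norm is finite on $\cD$, and $\|H_h\|=(2/\mu)\me^{-\mu h/2}$ for $h\ge0$.

The idea of the next lemma is taken from \cite{CDO}: one determines the sign of the difference of two solutions far ahead of the front, and steepness transports that sign to the front. Here the sign is read off from a single integral, and for that reason no hypothesis on the law of $\xi$ is required.

\begin{lemma}\label{weighted}
There are universal constants $c_0\in(0,1/\mu)$ and $t_0>0$ with the following property. If $\vp\in\cD$, $k\ge0$ and $\|\vp\|\le c_0\me^{-\gamma k}$, then
\[
u(t+k,x;\vp_y)\le\hu_y(t,x)\quad\text{for }y\in\R,\ t\ge t_0,\ x\ge y-2vt .
\]
\end{lemma}

\begin{proof}
After translating the environment we may take $y=0$.

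{\bf Step 1:} a weight. For the equation $q'=q^2-2(\gamma-r(x))$, the right-hand side is positive at $q=\mu$ and negative at $q=\mu/2$. So the interval $[\mu/2,\mu]$ is invariant as $x$ decreases. By compactness there is a solution on $\R$ with values in this interval. The function $\psi(x)=\exp(-\int_0^xq)$ satisfies
\[
\tfrac12\psi''+r\psi=\gamma\psi,\qquad0<\psi\le\rho,\qquad\int_0^\infty\psi\ge1/\mu .
\]
The semigroup $P_t$ generated by $\frac12\partial_x^2+r$ has a symmetric kernel, and $P_t\psi=\me^{\gamma t}\psi$. Duhamel's formula gives, for $u=u(\cdot,\cdot;\vp)$ and $\vp\in\cD$,
\begin{equation}\label{duh}
\me^{-\gamma t}\int u(t,x)\psi\,dx=\int\vp\psi\,dx-\int_0^t\me^{-\gamma s}\int\big(ru-\xi F(u)\big)\psi\,dx\,ds .
\end{equation}
By \eqref{quad}, the left-hand side is at most $\|\vp\|$.

{\bf Step 2:} a lower bound for $\hu_0$. Let $w=u(\cdot,\cdot;\eps H_0)$ with $\eps\in(0,1)$, and let $\kappa=2\mu/3$. By \eqref{lin},
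\[
w(t,x)\le\eps\me^{r_+t}\min\{1,\me^{\kappa x+\kappa^2t/2}\}.
\]
Splitting the integral at $x=-\kappa t/2$ and using $2\kappa>\mu$, we find
\[
\int w^2\psi\,dx\le C\eps^2\exp(2r_+t+\mu\kappa t/2)=C\eps^2\exp\big((2r_++2\gamma/3)t\big).
\]
Since $2r_+<\gamma/3$, \eqref{quad} and \eqref{duh} give $\me^{-\gamma t}\int w\psi\,dx\ge\eps/\mu-C\eps^2$. Fix a universal $\eps$ for which this number is positive, and call the number $2c_0$.

Now $\hu_0\ge w$, and $\int_{-2vt}^\infty\psi\le C\me^{2\mu vt}=C\me^{\gamma t/2}$. So there is a universal $t_0$ such that
\begin{equation}\label{ahead}
\int_{-\infty}^{-2vt}\hu_0(t,x)\psi(x)\,dx>c_0\me^{\gamma t}\quad\text{for }t\ge t_0 .
\end{equation}

{\bf Step 3:} conclusion. Suppose that $u(t+k,x_1;\vp)>\hu_0(t,x_1)$ for some $t\ge t_0$ and $x_1\ge-2vt$. Since $H_0$ is steeper than $u(k,\cdot;\vp)$, Lemma \ref{sturm}(i) gives $u(t+k,\cdot;\vp)\ge\hu_0(t,\cdot)$ on $(-\infty,x_1]$. By \eqref{ahead} and Step 1,
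\[
c_0\me^{\gamma t}<\int u(t+k,x;\vp)\psi\,dx\le\me^{\gamma(t+k)}\|\vp\|\le c_0\me^{\gamma t},
\]
which is impossible.
\end{proof}

By \eqref{speed}, for fixed $(s,x)$ the point $(\sigma_y+s,x)$ lies in the region of Lemma \ref{weighted} when $y$ is large. Apply the lemma with $k=1$ and $\vp=c_1H_0$, where $c_1=c_0\me^{-\gamma}/\|H_0\|<1$. Since $u(\cdot,\cdot;c_1H_y)\ge c_1\hu_y$, letting $y\to\infty$ gives
\begin{equation}\label{harnack}
c_1U(t+1,x)\le U(t,x)\quad\text{for }(t,x)\in\R^2 .
\end{equation}

\subsection{Scaling and the Liouville property}

\begin{proof}[Proof of Theorem \ref{thm-U}{\rm(i)}]
For $c>0$ and an entire solution $W\not\equiv1$, write $c\odot W=W^{cg_W}$. By Lemma \ref{super}, $Z_{c\odot W}=cZ_W$.

{\bf Step 1:} $c\odot U$ is steepest. Let $W\not\equiv1$ be an entire solution and put $W'=c^{-1}\odot W$. Then $c\odot W'=W$ by \eqref{mart}. Since $U$ is steeper than $W'$, the function $cg_U(t,\cdot)$ is steeper than $cg_{W'}(t,\cdot)$ for every $t$. By Lemma \ref{super}, $c\odot U$ is steeper than $W$.

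{\bf Step 2:} scaling is a time translation. We have $0<c\odot U<1$, because $Z_U(t)$ is positive with positive probability and finite with positive probability. By Lemma \ref{heav}, $c\odot U=U(\cdot+s(c),\cdot)$ for a unique number $s(c)$. Hence
\begin{equation}\label{scale}
cZ_U(t)=Z_U(t+s(c))\quad\text{almost surely, for each }t .
\end{equation}
The function $s$ is nondecreasing. Applying \eqref{scale} twice, and using \eqref{mart} and the strict monotonicity of $U$, we get $s(cc')=s(c)+s(c')$. Therefore $s(c)=\beta\log c$ for some $\beta\ge0$.

{\bf Step 3:} $\beta>0$. Otherwise \eqref{scale} shows that $Z_U(0)\in\{0,\infty\}$, and so $\Pb(Z_U(0)=0)=1/2$. On this event $\sum_\nu U(-s,X_\nu(s))\to0$ as $s\to\infty$. By \eqref{harnack}, $\sum_\nu U(1-s,X_\nu(s))\to0$ as well, which implies $Z_U(1)=0$. Then $U(1,0)\le1/2$ by \eqref{mart}, contradicting Lemma \ref{heav}.

Put $\lambda=1/\beta$ and $Z=Z_U(0)$. Then $Z_U(t)=\me^{\lambda t}Z$, and \eqref{mart} becomes \eqref{LS}. Letting $t\to\pm\infty$ in \eqref{LS}, we see that $0<Z<\infty$ almost surely.
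\end{proof}

The Liouville property is obtained by applying steepness to the difference of two solutions, taken in the sense of Lemma \ref{super}.

\begin{proof}[Proof of Theorem \ref{thm-U}{\rm(ii)}]
Write $U_s=U(\cdot+s,\cdot)$, and let $W\le U_{s_1}$ be an entire solution. Then $Z_W(t)\le\me^{\lambda(t+s_1)}Z<\infty$. Hence $g=g_{U_{s_1}}-g_W\ge0$ is admissible, and $W'=W^g$ satisfies
\begin{equation}\label{compl}
Z_{W'}(t)=\me^{\lambda(t+s_1)}Z-Z_W(t),\qquad0\le W'\le U_{s_1}.
\end{equation}

Given $s<s_1$, define $s_2<s_1$ by $\me^{\lambda s_2}=\me^{\lambda s_1}-\me^{\lambda s}$. The function $g'=g_{U_{s_1}}-g_{U_{s_2}}\ge0$ is admissible, and $W^{g'}=U_s$. Now
\[
g-g'=g_{U_{s_2}}-g_W,
\]
and $U_{s_2}$ is steeper than $W$. So $g(t,\cdot)$ is steeper than $g'(t,\cdot)$ for all $t$. By Lemma \ref{super}, $W'$ is steeper than $U_s$. On the other hand, $U_s$ is steeper than $W'$.

If $0<W'(0,0)<U_{s_1}(0,0)$, choose $s<s_1$ with $U_s(0,0)=W'(0,0)$. Then $W'=U_s$ by Lemma \ref{sturm}(ii). In the two remaining cases, the strong maximum principle gives $W'=0$ or $W'=U_{s_1}$. In every case \eqref{compl} shows that $Z_W(t)=c\,\me^{\lambda t}Z$ for a constant $c\ge0$. The assertion follows from \eqref{mart} and \eqref{LS}.
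\end{proof}

\subsection{Convergence with general initial data}

\begin{proof}[Proof of Theorem \ref{thm-U}{\rm(iii)}]
Let $\vp\in\cD^*\cap\cD_K$, and let $W$ be a limit of $u(\tau_y(\vp)+t,x;\vp_y)$ along a sequence $y\to\infty$. We have $\vp_y\le H_{y-K}$, and $\tau_y(\vp)-\sigma_{y-K}$ is bounded by Lemma \ref{hair}(ii) and \eqref{recenter}. By Lemma \ref{heav}, $W$ lies below a time translate of $U$. Since $W(0,0)=1/2$, statement (ii) gives $W=U$. This proves the locally uniform convergence.

To get \eqref{unif}, fix $\delta\in(0,1/2)$. By Lemma \ref{hair}(i), $u(t,0;\vp_y)\ge1-\delta$ for $t\ge\tau_y(\vp)+T_\delta$. The same lemma shows that $u(t,0;\vp_y)<\delta$ for $1\le t\le\tau_y(\vp)-T_\delta$, since the value at time $\tau_y(\vp)$ is $1/2$. For $t\le1$ and large $y$, the last bound follows from \eqref{lin}. Together with the limits of $U$ as $t\to\pm\infty$, this gives \eqref{unif}.
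\end{proof}

\section{The extremal process: proof of Theorem \ref{thm-ext}}

Throughout this section the environment is fixed. We define
\[
I_y(\vp)=\exp\big(\lambda(\sigma_y-\tau_y(\vp))\big)\ \text{ for }\vp\in\cD^*,\qquad I_y(\vp)=0\ \text{ for }\vp\in\cD\setminus\cD^* .
\]
For each $\vp$, this quantity is bounded as $y\to\infty$, and it is nondecreasing in $\vp$. We also put $\alpha=\lambda/\gamma$ and $\Lambda(c)=1-\Eb\,\me^{-cZ}$. The function $\Lambda$ is an increasing homeomorphism from $[0,\infty)$ onto $[0,1)$, and $\Lambda(\me^{\lambda t})=U(t,0)$.

\subsection{Generating functionals at the front}

\begin{lemma}\label{stable}
Let $\vp,\vp'\in\cD$.
\begin{itemize}
\item[(i)] For every bounded $\cF_\infty$-measurable $Y$, locally uniformly in $s\in\R$,
\[
\Eb\big[Y\,G(\vp,\cE_{\sigma_y+s,y})\big]-\Eb\big[Y\exp(-\me^{\lambda s}I_y(\vp)Z)\big]\to0\quad\text{as }y\to\infty .
\]
\item[(ii)] If $\|\vp-\vp'\|\le c_0$, then
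\[
\limsup_{y\to\infty}\big|\Lambda(I_y(\vp))-\Lambda(I_y(\vp'))\big|\le\Lambda\big((\|\vp-\vp'\|/c_0)^\alpha\big).
\]
\item[(iii)] There is a universal $C_0$ such that, for $h\ge0$,
\[
h/\mu-C_0\le\liminf_{y\to\infty}(\sigma_{y+h}-\sigma_y)\le\limsup_{y\to\infty}(\sigma_{y+h}-\sigma_y)\le C(H_h).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that $\vp\in\cD^*$. By approximation in $L^1$, we may also assume that $Y$ is $\cF_n$-measurable for some $n$. It suffices to consider a sequence along which $s+\sigma_y-\tau_y(\vp)$ converges to some $t$. By the branching property and Theorem \ref{thm-U}(iii),
\begin{align*}
\Eb\big[G(\vp,\cE_{\sigma_y+s,y})\,\big|\,\cF_n\big]&=\prod_{\nu\in N_n}\big(1-u(\sigma_y+s-n,X_\nu(n);\vp_y)\big)\\
&\longrightarrow\prod_{\nu\in N_n}\big(1-U(t-n,X_\nu(n))\big).
\end{align*}
By \eqref{mart}, the limit equals $\Eb[\exp(-\me^{\lambda t}Z)\,|\,\cF_n]$. This gives (i).

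(ii) We may assume that $\|\vp-\vp'\|>0$. Define $k\ge0$ by $\|\vp-\vp'\|=c_0\me^{-\gamma k}$. By \eqref{subadd} and Lemma \ref{weighted}, for large $y$,
\[
|u(\sigma_y,0;\vp_y)-u(\sigma_y,0;\vp'_y)|\le\hu_y(\sigma_y-k,0).
\]
The right-hand side tends to $U(-k,0)=\Lambda(\me^{-\lambda k})$. It remains to apply (i) with $Y=1$ and $s=0$.

(iii) The upper bound is Lemma \ref{hair}(ii). The lower bound is trivial if $\|H_h\|>c_0$ and $C_0$ is large enough. Otherwise it follows from (ii) with $\vp=H_h$ and $\vp'=0$, because $I_y(H_h)=\me^{-\lambda(\sigma_{y+h}-\sigma_y)}$ and $\mu/(2\gamma)=1/\mu$.
\end{proof}

\subsection{Limit points are cluster measures}

Let $\cD_c$ be the set of $\vp\in\cD$ that extend continuously to $(-\infty,\infty]$ with values in $[0,1)$. For such $\vp$, the product $G(\vp,\zeta)$ is defined for all $\zeta\in\cN$. The {\bf generating functional} of a random element $\zeta$ of $\cN$ assigns to $\vp\in\cD_c$ the expectation of $G(\vp,\zeta)$. We use two classical facts \cite[Chapters 3 and 4]{Ka}.
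\begin{itemize}
\item[(P1)] Suppose that generating functionals converge pointwise on $\cD_c$ to a functional $\mathcal L$, and that $\mathcal L(\eps\vp)\to1$ as $\eps\to0$ for each $\vp$. Then the point processes converge in law, and $\mathcal L$ is the generating functional of the limit.
\item[(P2)] The generating functional of an infinitely divisible point process has the form $\exp(-\int(1-G(\vp,\zeta))Q(d\zeta))$. Here $Q$ is a unique measure on $\cN\setminus\{0\}$, and $Q(\max\zeta\ge h)<\infty$ for all $h$.
\end{itemize}

\begin{lemma}\label{closure}
Let $I:\cD\to[0,\infty)$ be continuous for $\|\cdot\|$ on each $\cD_K$, and suppose that
\begin{equation}\label{normb}
I(\vp)\le(\|\vp\|/c_0)^\alpha\quad\text{whenever }\|\vp\|\le c_0 .
\end{equation}
Assume that $\me^{-zI}$ is a generating functional for arbitrarily small $z>0$. Then $I=Q[\cdot]$ on $\cD$ for a unique cluster measure $Q$.
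\end{lemma}

\begin{proof}
The set of $z\ge0$ for which $\me^{-zI}$ is a generating functional is stable under addition, and it is closed by (P1) and \eqref{normb}. So it is all of $[0,\infty)$. Thus $\me^{-I}$ is infinitely divisible, and (P2) provides a measure $Q$ with $I=Q[\cdot]$ on $\cD_c$. Applying \eqref{normb} to functions supported in $[h,\infty]$ and letting $h\to\infty$, we see that $Q(\max\zeta=\infty)=0$.

By monotone convergence, $Q[\cdot]$ satisfies \eqref{normb} for lower semicontinuous $\vp\in\cD$. Every $\vp\in\cD$ lies below such a function with almost the same norm, so \eqref{normb} holds for $Q[\cdot]$ whenever $\|\vp\|<c_0$. By \eqref{subadd}, $Q[\cdot]$ is continuous for $\|\cdot\|$. Since $\cD_c\cap\cD_K$ is dense in $\cD_K$, we conclude that $I=Q[\cdot]$ on $\cD$.
\end{proof}

Let $\cK$ be the set of cluster measures $Q$ such that $Q[\cdot]$ satisfies \eqref{normb}, $Q[H_0]=1$, and
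\begin{equation}\label{tails}
h/\mu-C_0\le\lambda^{-1}\big|\log Q[H_{\pm h}]\big|\le C(H_h)\quad\text{for }h\ge0 .
\end{equation}
This set depends on the environment only through $\lambda$. Fix a sequence $(\vp^j)$ in $\cD^*$ that contains a dense subset of each $\cD_K$, $K\in\mathbb N$, and put
\[
d(I,I')=\sum_j2^{-j}\min\{1,|I(\vp^j)-I'(\vp^j)|\}.
\]
For the finitely many $j$ that matter at any given accuracy, $I_y(\vp^j)$ is defined when $y$ is large; we set undefined values equal to $0$. We identify $Q$ with $Q[\cdot]$.

By \eqref{subadd} and \eqref{normb}, the elements of $\cK$ are equicontinuous for $\|\cdot\|$, and by \eqref{tails} they are uniformly bounded on each $\cD_K$. So $d$ metrizes the convergence in $\cK$. A diagonal argument, (P1) and Lemma \ref{closure} show that $\cK$ is compact.

\begin{prop}\label{limitpts}
Every sequence $y_n\to\infty$ has a subsequence along which $I_{y_n}(\vp)\to Q[\vp]$ for all $\vp\in\cD$, for some $Q\in\cK$. Along this subsequence, for every convergent sequence $s_n\to s$, the pair $(Z,\cE_{\sigma_{y_n}+s_n,y_n})$ converges in law to $(Z,\Gamma(\me^{\lambda s}ZQ))$.
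\end{prop}

\begin{proof}
Choose a subsequence along which $I_{y_n}(\vp^j)$ converges for every $j$. By Lemma \ref{stable}(ii), $I_{y_n}(\vp)$ then converges to some $I(\vp)$ for every $\vp\in\cD$. The same lemma shows that $I$ is continuous on each $\cD_K$ and satisfies \eqref{normb}. Clearly $I(H_0)=1$, and \eqref{tails} follows from Lemma \ref{stable}(iii).

Let $A\in\cF_\infty$ have positive probability. By Lemma \ref{stable}(i) with $Y=\mathbf 1_A$ and by (P1), the map $\vp\mapsto\Eb[\me^{-ZI(\vp)}\,|\,A]$ is a generating functional. Take $A=\{|Z-z|<\eps\}$, where $z$ is in the support of $Z$, and let $\eps\to0$. By (P1) again, $\me^{-zI}$ is a generating functional.

We check that the support of $Z$ contains arbitrarily small positive numbers. Consider the event that no branching occurs before time $t$ and that the particle is in $[-1,1]$ at time $t$. It gives
\[
\Eb\exp(-\me^{\lambda t}Z)=1-U(t,0)\ge c\,t^{-1/2}\me^{-\xi_+t}\quad\text{for }t\ge1,
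\]
with some $c>0$. This would be impossible if $Z$ were bounded below by a positive constant. Since $Z>0$ almost surely, the support has the required property.

Lemma \ref{closure} now shows that $I=Q[\cdot]$ with $Q\in\cK$. The joint convergence follows from Lemma \ref{stable}(i) with $Y=\me^{-aZ}$, $a\ge0$.
\end{proof}

The use of infinite divisibility to produce clusters is familiar from the homogeneous case; see \cite{Ma}.

\begin{proof}[Proof of Theorem \ref{thm-ext}]
For each $y$ we have $\hu_y(t,0)\to1$, and so $m_t\to\infty$. By \eqref{unif} with $\vp=H_0$ and $y=m_t$, we get $U(t-\sigma_{m_t},0)\to1/2$. Hence
\begin{equation}\label{tsig}
t-\sigma_{m_t}\to0 .
\end{equation}
Let $Q_t$ be a point of $\cK$ nearest to $I_{m_t}$ for the distance $d$. By Proposition \ref{limitpts}, every sequence of times tending to $\infty$ has a subsequence along which $I_{m_t}$ and $Q_t$ converge on $\cD$ to the same element of $\cK$. Thus $I_{m_t}(\vp)-Q_t[\vp]\to0$ for every $\vp\in\cD$.

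Statement (ii) now follows from Lemma \ref{stable}(i), \eqref{tsig} and Proposition \ref{limitpts}. Statement (iii) follows from the definition of $I_{m_t}(H_h)$ and \eqref{tsig}.

By Proposition \ref{limitpts}, $\cE_t$ is tight as $t\to\infty$. Taking $\vp=H_h$ in (ii), we obtain
\[
\Pb(M_t-m_t\ge h)-\Lambda(Q_t[H_h])\to0 .
\]
By \eqref{tails}, $Q[H_h]$ tends to $0$ as $h\to\infty$ and to $\infty$ as $h\to-\infty$, uniformly for $Q\in\cK$. So $M_t-m_t$ is tight as $t\to\infty$. Tightness over bounded time intervals is clear, and (i) is proved.
\end{proof}

\section{Stationary ergodic environments: proof of Theorem \ref{thm-erg}}

We regard $\PP$ as a complete probability measure on $C(\R)$. For $t>0$, the value $u(t,x;\vp)$ is continuous in $(t,x,\xi)$. Therefore arrival times, the solution $U$ and the law of $Z$ depend measurably on the environment. So does $\lambda$, since $U(\lambda^{-1}\log2,0)=1-\Eb^\xi\me^{-2Z}$.

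The steepest solution for $\theta_y\xi$ is a time translate of $U(\cdot,\cdot+y)$. The relation $2\odot U=U(\cdot+\lambda^{-1}\log2,\cdot)$, which determines $\lambda$, is not affected by translations. Hence $\lambda$ is shift invariant and almost surely constant. In particular, the set $\cK$ is deterministic.

It remains to show that $I_y$ is asymptotically a function of $\theta_y\xi$. For this we fix the initial data and move the point of observation away.

\subsection{The delay between two solutions}

Fix $\vp\in\cD^*\cap\cD_0$, and write $u=u(\cdot,\cdot;\vp)$ and $\hu=\hu_0$. For $y\ge1$, let $a_y$ and $a_y+D_y$ be the first times at which $\hu(\cdot,-y)$ and $u(\cdot,-y)$ equal $1/2$. Thus
\begin{equation}\label{dict}
a_y(\theta_y\xi)=\sigma_y(\xi),\qquad D_y(\theta_y\xi)=\tau_y(\vp)-\sigma_y\in[0,C(\vp)].
\end{equation}
For $\delta>0$, put
\[
e_y=\sup_{s\ge0}\Big(1-\frac{u(a_y+D_y+s,-y)}{\hu(a_y+s,-y)}\Big)^+,\qquad b^\delta_y=\hu(a_y+\delta,-y)-\frac12 .
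\]
By \eqref{unif}, in every environment,
\begin{equation}\label{good}
e_y(\theta_y\xi)\to0,\qquad b_y^\delta(\theta_y\xi)\to\beta^\delta(\xi):=U(\delta,0)-\tfrac12>0\quad\text{as }y\to\infty .
\end{equation}

The next lemma says that the delay $D_y$ is almost nonincreasing in $y$.

\begin{lemma}\label{almost}
If $y'>y\ge1$, $a_{y'}\ge a_y$ and $e_y\le b^\delta_{y'}$, then $D_{y'}\le D_y+\delta$.
\end{lemma}

\begin{proof}
Let $0<\eta<a_y$. Since $H_0$ is steeper than $u(D_y+\eta,\cdot)$, the function $\hu(a_y-\eta,\cdot)$ is steeper than $u(a_y+D_y,\cdot)$. At $x=-y$, the first function is less than $1/2$ and the second equals $1/2$. Hence the first is at most the second on $(-\infty,-y]$. Letting $\eta\to0$, we obtain
\[
\hu(a_y,x)\le u(a_y+D_y,x)\quad\text{for }x\le-y .
\]
The function $(1-e_y)\hu(a_y+s,x)$ is a subsolution. It lies below $u(a_y+D_y+s,x)$ at $s=0$ for $x\le-y$. By the definition of $e_y$, it also does so at $x=-y$ for $s\ge0$. The comparison principle extends the inequality to all $s\ge0$ and $x\le-y$.

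At $x=-y'$ and $s=a_{y'}-a_y+\delta$ this gives
\[
u(a_{y'}+D_y+\delta,-y')\ge(1-e_y)\big(\tfrac12+b^\delta_{y'}\big)\ge\tfrac12,
\]
where we used $\frac12+b_{y'}^\delta\le1$ and $e_y\le b_{y'}^\delta$. Hence $D_{y'}\le D_y+\delta$.
\end{proof}

We call a bounded family of functions $f_y(\xi)$ {\bf negligible} if $f_y\to0$ in $\PP$-probability and $R^{-1}\int_1^R|f_y|\,dy\to0$ almost surely.

\begin{prop}\label{delay}
There is a bounded measurable function $D(\xi)$ such that the family $\tau_y(\vp)-\sigma_y-D(\theta_y\xi)$ is negligible.
\end{prop}

\begin{proof}
By \eqref{good} and stationarity, $e_y\to0$ in probability. So $\Omega_0=\{\liminf_{y\to\infty}e_y=0\}$ has full measure. On $\Omega_0$ we define the nondecreasing limit
\[
D=\lim_{\eps\downarrow0}\ \inf\{D_y:\ y\ge1/\eps,\ e_y\le\eps\},
\]
and we put $D=0$ elsewhere. For $\delta,b>0$ and $\eps\in(0,1)$, let $A(\delta,b,\eps)$ be the set of environments for which some $y\ge1/\eps$ satisfies
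\[
e_y\le\eps,\qquad b_y^\delta\ge b,\qquad|D_y-D|>2\delta .
\]
Since $\PP$ is complete, $D$ and these sets are measurable by the measurable projection theorem. The sets decrease as $\eps\downarrow0$.

{\bf Step 1:} $\PP(A(\delta,b,\eps))\to0$ as $\eps\to0$. Let $\xi\in\Omega_0$. By the definition of $D$, there is $y_1\ge1$ with $e_{y_1}\le b$ and $D_{y_1}\le D+\delta$. By \eqref{speed}, $a_y\ge a_{y_1}$ for large $y$. Lemma \ref{almost} then gives $D_y\le D+2\delta$ for all large $y$ with $b^\delta_y\ge b$. On the other hand, if $\eps$ is small, then $D_y\ge D-\delta$ whenever $y\ge1/\eps$ and $e_y\le\eps$. So $\xi\notin A(\delta,b,\eps)$ for small $\eps$.

{\bf Step 2:} convergence in probability. For $y\ge1/\eps$,
\[
\PP(|D_y-D|>2\delta)\le\PP(e_y>\eps)+\PP(b_y^\delta<b)+\PP(A(\delta,b,\eps)).
\]
Let $y\to\infty$, then $\eps\to0$, and then $b\to0$. By \eqref{good}, stationarity and Step 1, $D_y\to D$ in probability. By stationarity and \eqref{dict}, this is the first required property.

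{\bf Step 3:} convergence in the mean over $y$. Take $\xi$ such that the ergodic theorem holds for all the sets $A(\delta,b,\eps)$ with rational parameters. Fix a rational $\delta$ and a rational $b\in(0,\beta^\delta(\xi))$. By \eqref{good}, for each rational $\eps$ and all large $y$, we have $|D_y-D|(\theta_y\xi)\le2\delta$ unless $\theta_y\xi\in A(\delta,b,\eps)$. So the set of $y$ where this inequality fails has upper density at most $\PP(A(\delta,b,\eps))$. Letting $\eps\to0$ and then $\delta\to0$ completes the proof.
\end{proof}

In terms of equation \eqref{E}, this shows that two solutions with compactly supported data reach a remote point with a time lag that converges in probability. The limit plays the role of the difference of their Bramson shifts.

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm-erg}{\rm(i)} and {\rm(iii)}]
By \eqref{recenter}, for any $\vp\in\cD^*$ the quantity $\tau_y(\vp)-\sigma_y$ is the difference of two delays of the type treated in Proposition \ref{delay}. Hence there are bounded measurable functions $I(\vp^j,\xi)$ such that
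\[
d\big(I_y,I(\cdot,\theta_y\xi)\big)\quad\text{is negligible}.
\]
By Proposition \ref{limitpts}, $d(I_y,\cK)\to0$ almost surely. So $d(I(\cdot,\theta_y\xi),\cK)\to0$ in probability. The law of this distance does not depend on $y$, and therefore the distance vanishes almost surely. Since $\cK$ is compact, we obtain a measurable map $\xi\mapsto Q_\xi\in\cK$ such that
\begin{equation}\label{negl}
d(I_y,Q_{\theta_y\xi})\quad\text{is negligible}.
\end{equation}
By Lemma \ref{stable}(ii) and the equicontinuity of $\cK$, the family $I_y(\vp)-Q_{\theta_y\xi}[\vp]$ is then negligible for every $\vp\in\cD$. Statement (i) follows from Lemma \ref{stable}(i).

In the same way, for $a\ge0$,
\[
\Eb^\xi\big[\me^{-aZ}G(\vp,\cE_{\sigma_y,y})\big]-\Eb^\xi\exp\big(-(a+Q_{\theta_y\xi}[\vp])Z\big)\to0\quad\text{in probability}.
\]
If $\PP$ is mixing, then $Q_{\theta_y\xi}$ is asymptotically independent of the law of $Z$ under $\Pb^\xi$, since the latter is a measurable function of $\xi$. Taking expectations gives (iii).
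\end{proof}

To pass from levels to times, let $Q\in\cK$. The function $h\mapsto Q[H_h]$ is continuous and nonincreasing, with limits $\infty$ and $0$. For $s\ge0$ we put
\[
\ell(Q)=-\lambda^{-1}\log Q[H_1],\qquad h_Q(s)=\max\{h:\ Q[H_h]=\me^{-\lambda s}\}.
\]
We let $Q^s$ be the cluster measure defined by
\[
Q^s[\vp]=\me^{\lambda s}\,Q[\vp(\cdot-h_Q(s))].
\]
It describes the front after a further time $s$, recentered at the new median. The measure in Theorem \ref{thm-erg}(ii) is
\begin{equation}\label{Pi}
\Pi=\frac1{\EE\,\ell(Q_\xi)}\ \EE\int_0^{\ell(Q_\xi)}\delta_{Q_\xi^s}\,ds .
\end{equation}
We shall see below that the denominator is positive.

\begin{proof}[Proof of Theorem \ref{thm-erg}{\rm(ii)}]
Fix $\xi$ such that the mean over $y$ in \eqref{negl} tends to $0$, and such that the empirical distribution of $(Q_{\theta_y\xi})_{1\le y\le R}$ on $\cK$ converges to the law of $Q_\xi$. Almost every $\xi$ has these properties. For a bounded continuous $f$, put
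\[
f_t=\Eb^\xi f(Z,\cE_t),\qquad\Psi(Q)=\int_0^{\ell(Q)}\Eb^\xi f\big(Z,\Gamma(ZQ^s)\big)\,ds .
\]

\begin{claim}\label{window}
The function $\Psi$ is continuous on $\cK$. If $y_n\to\infty$ and $d(I_{y_n},Q)\to0$ for some $Q\in\cK$, then
\[
\int_{\sigma_{y_n}}^{\sigma_{y_n+1}}f_t\,dt\to\Psi(Q).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{window}]
For all but countably many $s$, the number $h_Q(s)$ is the only solution of $Q[H_h]=\me^{-\lambda s}$. Fix such an $s$. If $Q_n\to Q$ in $\cK$, then $h_{Q_n}(s)\to h_Q(s)$. By equicontinuity, $Q_n^s\to Q^s$. Also $\ell(Q_n)\to\ell(Q)$. The continuity of $\Psi$ follows from (P1) and dominated convergence.

For the second assertion, Proposition \ref{limitpts} shows that $I_{y_n}\to Q$ on $\cD$. In particular $\sigma_{y_n+1}-\sigma_{y_n}\to\ell(Q)$. Put $t_n=\sigma_{y_n}+s$. By Lemma \ref{stable}(i),
\[
\Pb^\xi(M_{t_n}\ge y_n+h)\to\Lambda\big(\me^{\lambda s}Q[H_h]\big).
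\]
The limit is larger than $1/2$ for $h<h_Q(s)$ and smaller than $1/2$ for $h>h_Q(s)$. Hence $m_{t_n}-y_n\to h_Q(s)$. Translation is jointly continuous on $\R\times\cN$, so Proposition \ref{limitpts} shows that $(Z,\cE_{t_n})$ converges in law to $(Z,\Gamma(ZQ^s))$. Dominated convergence in $s$ finishes the proof of the claim.
\end{proof}

By the claim, the compactness of $\cK$ and the choice of $\xi$,
\[
\frac1R\int_1^R\int_{\sigma_y}^{\sigma_{y+1}}f_t\,dt\,dy\to\bar\Psi\quad\text{as }R\to\infty,
\]
where $\bar\Psi$ is the integral of $\Psi$ against the law of $Q_\xi$. Since $\sigma$ is nondecreasing, the set $\{y\in[1,R]:\sigma_y\le t<\sigma_{y+1}\}$ has length at most $1$ for every $t$, and exactly $1$ for $\sigma_2\le t<\sigma_R$. It is empty for $t\ge\sigma_{R+1}$, and $\sigma_{R+1}-\sigma_R$ is bounded. By Fubini's theorem,
\[
\frac1R\int_1^{\sigma_R}f_t\,dt\to\bar\Psi .
\]
The choice $f=1$ gives $\sigma_R/R\to\EE\,\ell(Q_\xi)$, and this limit is at least $1/v$ by \eqref{speed}. We divide the two limits and use once more that $\sigma_{R+1}-\sigma_R$ is bounded. This gives the first formula of (ii), with $\Pi$ as in \eqref{Pi}.

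For $\Pi$-almost every $Q$, the process $\Gamma(ZQ)$ is almost surely nonzero, and its maximum has the continuous distribution function $h\mapsto\Eb^\xi\exp(-ZQ[H_h])$. Since the maximum is continuous on $\cN\setminus\{0\}$, the second formula follows from the first.
\end{proof}

\end{document}
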